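\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\LG}{\mathfrak{g}}
\newcommand{\LT}{\mathfrak{t}}
\newcommand{\LA}{\mathfrak{a}}
\newcommand{\LZ}{\mathfrak{z}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\re}{\operatorname{Re}}
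\newcommand{\GKdim}{\operatorname{GKdim}}
\newcommand{\Xbar}{\overline{T^*(G/N)}}

\title{Kazhdan's Forms of the Principal Series over the Real Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}
In this paper we attach an analogue of the Weil representation to every maximal torus of a real semisimple group. This carries out, over $\R$, Kazhdan's proposal \cite{KL}, \cite{Ka2} that each series of representations should be a \emph{form} of the principal series, obtained by twisting with the Gelfand--Graev action:

\begin{Theorem}\label{main}
Let $G$ be a simply connected semisimple group over $\R$, and let $T$ be a maximal torus defined over $\R$. To each positive system of imaginary roots of $T$ one can attach a real form $*$ of $\D=\D(G/N)$ and a $(\D,K\times T_c)$-module $\WW$ with the following properties.
\begin{enumerate}
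\item The $\D$-module $\WW$ is simple, and its Gelfand--Kirillov dimension is $\frac12\dim\Xbar$.
\item For every character $\chi:T(\R)\to\C^\times$, the space $\Theta(\chi)$ of $\chi$-coinvariants of $\WW$ is isomorphic to the standard module $I_P(\chi)$, for any $P$ with respect to which $\chi$ is dominant.
\item There is a positive definite Hermitian form on $\WW$ with $\langle Df,f'\rangle=\langle f,D^*f'\rangle$ for all $D\in\D$. The completion of $\WW$ is the unitary representation
\[\int^{\oplus}\Theta(\chi)\boxtimes\chi\;d\chi\]
of $G(\R)\times T(\R)$, where $d\chi$ is Haar measure on the group of unitary characters.
\end{enumerate}
\end{Theorem}

Here $N$ is the unipotent radical of a complex Borel subgroup containing $T$, and $\D$ is the ring of algebraic differential operators on $G/N$. This ring contains $\LG\oplus\LT$. It quantizes the affine closure $\Xbar$, which has conical symplectic singularities by Gannon's proof \cite{Ga} of a conjecture of Ginzburg and Kazhdan \cite{GK}. A \emph{real form} of $\D$ is an antilinear anti-involution with $x^*=-\bar x$ for $x\in\LG\oplus\LT$. The groups $K\subseteq G(\R)$ and $T_c\subseteq T(\R)$ are maximal compact. Finally, $I_P(\chi)$ is parabolically induced from the discrete series, or limit of discrete series, attached to $\chi$; see Section \ref{families}.

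Theorem \ref{main} exhibits the Langlands classification as a theta correspondence. The irreducible quotients of $\Theta(\chi)$ lie in the functorial lift of $\chi$, and every irreducible admissible representation of $G(\R)$ is such a quotient (Corollary \ref{howe}). We also prove a converse, which shows that the algebra $\D$ detects temperedness:

\begin{Theorem}\label{converse}
Let $*$ be any real form of $\D$.
\begin{enumerate}
\item Every unitary representation of $(\D,*)$, in the sense of Definition \ref{unitaryrep}, is tempered as a representation of $G(\R)$.
\item If $T(\R)$ is compact, then every simple $(\D,K\times T_c)$-module which is unitary for $*$ is a Gelfand--Graev twist of one of the modules $\WW$.
\end{enumerate}
\end{Theorem}

For $G=\SL_2$ the ring $\D$ is a Weyl algebra, and $\WW$ is the Fock model of the Weil representation of $\SL_2\times\operatorname{SO}(1,1)$ or $\SL_2\times\operatorname{SO}(2)$. For $\SL_3$ the variety $\Xbar$ is the minimal nilpotent orbit closure of type $D_4$, and Kazhdan \cite{Ka1} obtained the lift from tori by restricting a minimal representation. Conjectural models for $\operatorname{GL}_n$ are proposed in \cite{Ka2}, and the analogous problem over finite fields is the subject of \cite{KL} and \cite{BP}.

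For split $T$ our Hilbert space is $L^2(G(\R)/N(\R))$ with its usual action of $\D$. Schwartz spaces and differential operators in this untwisted setting are studied in \cite{BK}, \cite{BBP} and, for related spaces, \cite{Hs}. For compact $G(\R)$ the module $\WW$ is $\mathcal O(G/N)$, whose hidden symmetries go back to \cite{BF} and \cite{GZ}. Modules over $\D$ are used as families of $\LG$-modules in \cite{Ki}. Our methods are archimedean, and we prove nothing about the $p$-adic or global parts of Kazhdan's program.

\subsection{Outline of Proof}
In the cases of $\SL_2$ and $\SL_3$, the algebra $\D$ is governed by a larger Lie algebra, and one restricts a known representation. No such Lie algebra is available in general. Moreover, unless $T$ lies in a real Borel subgroup, the polarization $T^*(G/N)\to G/N$ is not defined over $\R$. The direct integral in Theorem \ref{main} is easy to write down as a representation of $G(\R)\times T(\R)$. The difficulty is to make $\D$ act on it, since $\D$ moves $\chi$ across the walls of the Weyl chambers and off the unitary axis.

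Our main tool is a formula for the leading terms of the generators of $\D$ (Proposition \ref{leading}). In Section \ref{compact} we treat compact $T(\R)$. There $\WW$ is the socle of a local cohomology module, and positivity follows by comparison with the compact form of $G$. For general $T$ we induce this module from a Levi subgroup, obtaining one family of representations for each parabolic $P$. In Section \ref{intertwining} we show that the intertwining operators between these families commute with $\D$, up to constants, once they are normalized by $\gamma$-factors. This forces them to be holomorphic on half-spaces opposite to their domains of convergence. In Section \ref{proofs} we glue the families to a vector bundle on the space of characters. The module $\WW$ is its space of algebraic sections, multiplied by a product of $L$-factors which plays the role of the Gaussian.

\section{Recollections on Differential Operators on the Basic Affine Space}\label{recollections}
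The facts in this section are known; see \cite{BBP}, \cite{LS} and \cite[Section 3]{GR}. We identify algebraic groups with their complex points.

\subsection{Notation}
Fix a Borel subgroup $B=TN$, whose roots we call positive, and set $Y=G/N$. Let $X$ be the character lattice of $T$, let $\Phi$ be the set of roots and $W$ the Weyl group, and let $\rho$ be half the sum of the positive roots. For $\lambda\in\LT^*$ we write $\lambda_\alpha=\langle\lambda,\alpha^\vee\rangle$. The irreducible $G$-module with extremal weight $\mu$ is $V_\mu$. We set $(a)_m=\Gamma(a+m)/\Gamma(a)$, and we write $\doteq$ for equality up to a nonzero constant.

We let $T$ act on functions by $(tf)(g)=f(gt^{-1})$, and we send $h\in\LT$ to the resulting vector field minus $\rho(h)$. This embeds $S=\Sym(\LT)$ in $\D$, and the center of $U(\LG)$ maps to $S$ by the Harish-Chandra isomorphism. The $T$-action gives a grading $\D=\bigoplus_{\mu\in X}\D_\mu$. With these conventions $\mathcal O(Y)=\bigoplus E_\mu$, where $\mu$ runs over the \emph{antidominant} weights and $E_\mu\cong V_\mu$.

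\subsection{The Gelfand--Graev Action}\label{GG}
The group $W$ acts on $\D$ by automorphisms $F_w$ which fix $U(\LG)$ and act on $\LT$ in the usual way. For a simple root $\alpha$ with minimal parabolic $P_\alpha$, the fibers of $Y\to G/[P_\alpha,P_\alpha]$ are punctured symplectic planes, and $F_{s_\alpha}$ is the Fourier transform along them.

Suppose that $T_1N_1$ is another Borel subgroup and that $gT_1g^{-1}=T$. Composing a right translation with some $F_w$ gives an isomorphism $\D(G/N_1)\cong\D$ which is the identity on $\LG$ and is $\operatorname{Ad}(g)$ on $\LT_1$. In particular, we identify the rings attached to all Borel subgroups containing $T$, compatibly with $\LG\oplus\LT$.

\begin{Lemma}\label{generators}
The ring $\D$ is a simple domain, and $\D_0$ is generated by $\LG$ and $\LT$. For every $\mu\in X$:
\begin{enumerate}
\item $\Hom_G(V,\D_\mu)=0$ if $\mu$ is not a weight of $V$, and $\Hom_G(V_\mu,\D_\mu)$ is a free $S$-module of rank one. We choose a generator $\iota_\mu$ and denote its image by $E_\mu$. For antidominant $\mu$ this agrees with the notation above, and $F_w(E_\mu)=E_{w\mu}$.
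\item $\D_\mu=E_\mu\D_0=\D_0E_\mu$.
\end{enumerate}
\end{Lemma}

Simplicity is proved in \cite{LS}. The automorphisms $F_w$ reduce (1) and (2) to antidominant $\mu$. There (1) holds because the Harish-Chandra projection embeds $\Hom_G(V,\D_\mu)$ in $\Hom(V(\mu),S)$ and sends the inclusion of functions to a constant. Part (2) and the description of $\D_0$ follow from the same statements for symbols \cite[Section 3.6]{GR}.

\subsection{Parabolic Induction}\label{induction}
Let $P=LU\supseteq B$ be a parabolic subgroup with $T\subseteq L$. Write $\Phi(P)$ for the set of roots of $U$ and $2\rho_P$ for their sum. Let $Z_L$ be the center of $L$, with Lie algebra $\LZ$. Set $Y_L=L/(N\cap L)$ and $\D_L=\D(Y_L)$. The derived group $L'$ is simply connected, and
\begin{equation}\label{levi}
\D_{L,\mu}=\D_{L',\mu}\otimes e^\mu\Sym(\LZ),
\end{equation}
where $e^\mu$ denotes a function of weight $\mu$ on $Z_L^\circ$. Thus the Gelfand--Graev action and parts (1) and (2) of Lemma \ref{generators} extend to $L$.

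The map $Y\to G/P$ is Zariski locally trivial with fiber $Y_L$. Over an affine chart $\mathcal U$, the differential operators are therefore $\D(\mathcal U)\otimes\D_L$. Let $\NN$ be a $\D_L$-module with a compatible action of $L$, and let $\Ind\NN$ be the space of $\NN$-valued functions with $f(gp)=p^{-1}f(g)$. Then $\D$ acts on $\Ind\NN$. Explicitly, an element of $\D$ is a $P$-equivariant regular map $g\mapsto\sum c_j(g)\,u_j\otimes d_j$ from $G$ to
\[\bigl(U(\LG)\otimes\D_L\bigr)/(ux\otimes d+u\otimes dx: x\in\mathfrak p)\;\cong\;U(\mathfrak u^-)\otimes\D_L,\]
and it acts by
\begin{equation}\label{action}
(Df)(g)=\sum\nolimits_j c_j(g)\,d_j\,(R(u_j)f)(g),
\end{equation}
where $R$ is right differentiation. We use this both for algebraic functions and, when $P$ is real, for smooth functions on $G(\R)$. The copies of $\LT$ in $\D$ and $\D_L$ differ by the shift $\rho_P$, which vanishes on the coroots of $L$. For $P=P_\alpha$, the automorphism $F_{s_\alpha}$ acts only on the factor $\D_L$.

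\section{Leading Terms and Real Forms}
\subsection{Leading Terms of the Generators}
Keep the notation of Section \ref{induction}. Fix $\eta\in X$ and put $V=V_\eta$. Let $V^\eta$ be the $Z_L^\circ$-weight space of $V$ containing $V(\eta)$. Let $V^{>\eta}$ be the sum of the $Z_L^\circ$-weight spaces whose weights are $\eta$ plus a nonempty sum of roots in $\Phi(P)$. Exactly one irreducible $L$-summand of $V^\eta$ has the weight $\eta$, and we write $\operatorname{pr}$ for the projection onto it. Consider the maps
\[m_G:V\otimes\Ind\NN\to\Ind\NN,\quad v\otimes f\mapsto\iota_\eta(v)f,\qquad m_L:V^\eta\otimes\NN\to\NN,\quad v\otimes n\mapsto\iota^L_\eta(\operatorname{pr}v)n.\]
We identify $V\otimes\Ind\NN$ with $\Ind(V\otimes\NN)$ by sending $v\otimes f$ to $g\mapsto g^{-1}v\otimes f(g)$.

\begin{Proposition}\label{leading}
Suppose that $\Psi\in\Ind(V\otimes\NN)$ takes values in $(V^\eta\oplus V^{>\eta})\otimes\NN$, and let $\Psi^\eta$ be its $V^\eta$-component. Then, with a constant independent of $\NN$ and $\Psi$,
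\[m_G(\Psi)\doteq m_L\circ(p^P_\eta\,\Psi^\eta),\qquad\text{where}\quad p^P_\eta=\prod_{\alpha\in\Phi(P),\ \eta_\alpha>0}(\alpha^\vee)_{\eta_\alpha}\in S.\]
\end{Proposition}

\begin{proof}
By $G$-equivariance, the value of $\iota_\eta(v)$ at $g$ is $\sum u_j\otimes d_j(g^{-1}v)$. Here the $u_j$ are linearly independent $Z_L^\circ$-weight vectors in $U(\mathfrak u^-)$, and $d_j:V\to\D_{L,\eta}$ vanishes outside the $Z_L^\circ$-weight $\eta+\operatorname{wt}(u_j)$. Write the coproduct of $u_j$ as $\sum u_j'\otimes u_j''$. By the Leibniz rule, $m_G(\Psi)$ is obtained by applying $d_j$ to the $V$-factor of $\sum u_j'R(u_j'')\Psi$ and summing over $j$. For weight reasons, only the terms with $u_j''=1$, and only the component $\Psi^\eta$, contribute. Hence $m_G(\Psi)$ is obtained from $\Psi^\eta$ by the $L$-equivariant map $\sum d_j\circ u_j:V^\eta\to\D_{L,\eta}$. By Lemma \ref{generators}(1), this map is $v\mapsto\iota_\eta^L(\operatorname{pr}v)\,q^P_\eta$ for some $q^P_\eta\in S$.

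It remains to show that $q^P_\eta\doteq p^P_\eta$. Applying the formula just obtained to functions on $Y$, in one step and in two steps, gives $q^B_\eta\doteq q^P_\eta\,q^{B\cap L}_\eta$. It therefore suffices to treat $P=B$, for $G$ and for $L$. If $\eta$ is antidominant, then $E_\eta$ consists of functions and $q_\eta^B\doteq1$.

Next let $G=\SL_2$ and $\eta=m>0$, so that $E_\eta$ consists of the constant coefficient operators of degree $m$ on $\C^2$. Then $\Psi$ has the form $\sum_k\binom mk\partial_x^k\partial_y^{m-k}\otimes x^ky^{m-k}\varphi$. If $\varphi$ has degree $n$, then $m_G(\Psi)=(n+2)\cdots(n+m+1)\varphi$. Since $\alpha^\vee$ acts on $x^ky^{m-k}\varphi$ by $-n-m-1$, we get $q_\eta^B\doteq(\alpha^\vee)_m$.

In general, let $s=s_\alpha$ be a simple reflection with $\eta_\alpha<0$. The last sentence of Section \ref{induction} gives $q^{P_\alpha}_{s\eta}\doteq s(q^{P_\alpha}_\eta)$. Combined with the rank one case, this gives $q^B_{s\eta}\doteq s(q^B_\eta)\,(\alpha^\vee)_{-\eta_\alpha}$. The polynomials $p^B_\eta$ satisfy the same recursion.
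\end{proof}

As a consequence we recover the identity behind the main theorem of \cite{BBP}; compare also \cite{Kas}. For $\mu\in X$ define $b_\mu\in S$ by
\[b_\mu(\lambda)=\prod_{\alpha\in\Phi,\ \mu_\alpha>0}\ \prod_{k=1}^{\mu_\alpha}(\lambda_\alpha+k).\]
Note that $b_\mu(\lambda)\neq0$ if $\mu_\alpha\le0$ for every root $\alpha$ with $\lambda_\alpha\in\Z_{<0}$.

\begin{Corollary}\label{bfunction}
Let $e_i$ be a basis of $E_\mu$, and let $e^i$ be the dual basis of $E_{-\mu}$ for a suitably scaled invariant pairing. Then $\sum e^ie_i=b_\mu$. Consequently, if $M=\bigoplus M_\lambda$ is a weight module and $b_\mu(\lambda)\ne0$, then $\D_{-\mu}\otimes_{\D_0}M_{\lambda+\mu}\to M_\lambda$ is an isomorphism.
\end{Corollary}

\begin{proof}
Applying some $F_w$, we may assume that $\mu$ is antidominant. For a function $f$ of weight $\lambda$, the tensor $\sum e^i\otimes e_if$ corresponds to $f$ times a highest weight vector of $V_{-\mu}$. By Proposition \ref{leading}, $\sum e^ie_if\doteq p^B_{-\mu}(\lambda+\mu)f=\pm b_\mu(\lambda)f$. The inverse of the map in the last statement is $v\mapsto b_\mu(\lambda)^{-1}\sum e^i\otimes e_iv$.
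\end{proof}

\subsection{Real Forms}
We now use the real structures of $G$ and $T$. For $\lambda\in\LT^*$ set $\bar\lambda(h)=\overline{\lambda(\bar h)}$. The next lemma and its proof show that every real form of $\D$ is a Gelfand--Graev twist of the formal adjoint.

\begin{Lemma}\label{antiaut}
There is an antilinear anti-automorphism $*$ of $\D$ with $x^*=-\bar x$ for $x\in\LG\oplus\LT$. It satisfies $E_\mu^*=E_{\bar\mu}$, and it is unique up to composition with the action of an element of $T$.
\end{Lemma}

\begin{proof}
Choose $n$ in the normalizer of $T$, with image $w\in W$, such that $\bar B=nBn^{-1}$. The map $gN\mapsto\bar gnN$ induces an antilinear automorphism $c$ of $\D$, which is $x\mapsto \bar x$ on $\LG$ and $h\mapsto w^{-1}\bar h$ on $\LT$. The transpose $D\mapsto D^t$ for a $G$-invariant volume form is $-1$ on $\LG\oplus\LT$. So we may take $D^*=F_w(c(D^t))$. The equality $E_\mu^*=E_{\bar\mu}$ follows from Lemma \ref{generators}(1). By the same lemma, an automorphism which fixes $\D_0$ acts by a scalar on each $E_\mu$, and hence on each $\D_\mu$. These scalars are multiplicative in $\mu$, since $\D$ is a domain.
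\end{proof}

\section{The Weil Representation for Compact $T$}\label{compact}
\emph{Throughout this section we assume that $T(\R)$ is compact.} The Cartan involution is then $\theta=\operatorname{Ad}(x)$ for some $x\in T$, with $\alpha(x)=1$ for compact roots and $\alpha(x)=-1$ for noncompact roots.

For antidominant $\lambda\in X$, let $\pi_\lambda$ be the Harish-Chandra module of the discrete series, or limit of discrete series, with parameter $\lambda$ and the antidominant chamber. It is zero if $\lambda_\alpha=0$ for some compact simple root $\alpha$. Otherwise it is irreducible, unitary and tempered \cite[Chapter XII]{Kn}. Let $W_n\subseteq W$ be generated by the reflections in the noncompact simple roots.

\begin{Proposition}\label{compactcase}
There are a real form $*$ of $\D$ and a simple $\D$-module $\WW=\bigoplus_{\lambda\in X}\WW_\lambda$ which is unitary for $*$. We have $\WW_{u\lambda}\cong\pi_\lambda$ for $u\in W_n$ and antidominant $\lambda$, and all other weight spaces vanish. The center of $G$ acts on $\WW_\lambda$ by $\lambda+\rho$.
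\end{Proposition}

The proof occupies the rest of this section. We will use the fact that a simple weight module $M$ is determined by any one nonzero weight space $M_\lambda$, regarded as a $\D_0$-module. Indeed, $M$ is the unique simple quotient of $\D\otimes_{\D_0}M_\lambda$.

\subsection{The Module}
The subvariety $Z=K_\C N/N$ of $Y$ is smooth and closed, being the preimage of a closed $K_\C$-orbit in $G/B$. Let $M=H^{\operatorname{codim}Z}_Z(Y,\mathcal O_Y)$. By the Beilinson--Bernstein realization of the discrete series and their limits, $M_\lambda\cong\pi_\lambda$ for antidominant $\lambda$; see \cite{HMSW}. The center acts on $M_\lambda$ by $\lambda+\rho$. For antidominant $\mu$, the functions in $E_\mu$ have no common zero on $Y$, so
\begin{equation}\label{nokernel}
E_\mu v\ne0\quad\text{for every nonzero }v\in M.
\end{equation}
Hence a nonzero submodule of $M$ contains $M_{\lambda'}$ for some regular antidominant $\lambda'$. By Corollary \ref{bfunction} it then contains $M_\lambda$ for every antidominant $\lambda$, since $b_{\lambda'-\lambda}(\lambda)\ne0$. These weight spaces therefore generate a simple submodule, which we call $\WW$.

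Let $\alpha$ be a noncompact simple root, with fundamental weight $\omega_\alpha$. The weight $\omega_\alpha-\rho$ occurs in $\WW$ and is fixed by $s_\alpha$. Thus $\WW$ and its twist by $F_{s_\alpha}$ have a weight space in common, so they are isomorphic. We obtain, for each $u\in W_n$, a linear bijection
\[j_u:\WW\to\WW\quad\text{with}\quad j_u(Dv)=F_u(D)j_u(v).\]
In particular $\WW_{u\lambda}\cong\WW_\lambda$ as $\LG$-modules.

Now suppose that $\WW_\lambda\neq0$. After applying an element of $W_n$, we have $\lambda_\alpha\le0$ for all noncompact simple $\alpha$. Let $\mu=-\sum\max(\lambda_\alpha,0)\omega_\alpha$, summed over the simple roots. Then $\lambda+\mu$ is antidominant, and $\pi_{\lambda+\mu}\ne0$ by \eqref{nokernel}. This forces $\lambda_\alpha<0$ for all compact simple $\alpha$, so $\lambda$ is antidominant. This proves the claims about weight spaces.

\begin{Lemma}\label{bottom}
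If $\lambda$ is antidominant and $\WW_\lambda\ne0$, then $\WW_\lambda$ contains a nonzero vector which is killed by every function vanishing on $Z$.
\end{Lemma}

\begin{proof}
The sections of the determinant of the normal bundle of $Z$ form a subspace of $M$ which is killed by these functions. Its weight $\lambda$ part is the space of sections of the line bundle on the flag variety of $K_\C$ with weight $\lambda-\rho+2\rho_K$, where $2\rho_K$ is the sum of the positive compact roots. By the Borel--Weil theorem it is nonzero provided that $\lambda_\beta-\rho_\beta+2\le0$ for each simple root $\beta$ of $K_\C$. If $\beta$ is simple for $G$, then $\lambda_\beta\le-1$ and $\rho_\beta=1$. Otherwise $\lambda_\beta\le0$ and $\rho_\beta\ge2$.
\end{proof}

\subsection{Unitarity}
Let $*$ be as in Lemma \ref{antiaut}. The graded $K$-finite Hermitian dual of $\WW$ is a simple $\D$-module. Its antidominant weight spaces are again the $\pi_\lambda$, since these are unitary, so it is isomorphic to $\WW$. We obtain a nondegenerate sesquilinear form with
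\[\langle D^*v,v'\rangle=\langle v,Dv'\rangle,\]
for which the weight spaces are orthogonal. By Schur's lemma, its restriction to a nonzero $\WW_\lambda$ is $z_\lambda$ times a positive definite form, where $|z_\lambda|=1$. We will choose $*$ so that $z_\lambda$ is constant.

First apply this discussion to the compact real form of $G$, for which $\WW=\mathcal O(Y)$. Write $\dagger$ for the anti-automorphism in this case. Let $e_i$ be an orthonormal basis of weight vectors in $E_\mu$. By Corollary \ref{bfunction},
\[\sum e_i^\dagger e_i=c_\mu b_\mu\quad\text{for some }c_\mu\in\C^\times.\]
For sufficiently antidominant $\lambda$, the sign of $b_\mu(\lambda)$ is $(-1)^{d(\mu)}$, where $d(\mu)=\sum_{\alpha>0}\max(\mu_\alpha,0)$. Since $\sum\langle e_iv,e_iv\rangle=c_\mu b_\mu(\lambda)\langle v,v\rangle$ for $v$ of weight $\lambda$, the phase of $(-1)^{d(\mu)}c_\mu$ equals $z_{\lambda+\mu}/z_\lambda$ for all such $\lambda$. This phase is therefore multiplicative in $\mu$. Composing $\dagger$ with an element of $T$, we arrange that
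\begin{equation}\label{sign}
(-1)^{d(\mu)}c_\mu>0\quad\text{for all }\mu\in X.
\end{equation}

Return to the given real form of $G$. The involution $gN\mapsto\theta(g)N$ of $Y$ fixes $Z$ pointwise. It induces an involution $\theta$ of $\D$, which acts on a vector of weight $\eta$ in the $G$-module $E_\mu$ by $(\eta-\mu)(x)=\pm1$. We set $D^*=(\theta D)^\dagger$. Then $y^*=-\bar y$ for $y\in\LG\oplus\LT$, as required.

Let $\lambda$ and $\mu$ be antidominant, with $\WW_\lambda\neq0$, and let $u\in W_n$. Take $v\in\WW_\lambda$ as in Lemma \ref{bottom}. A function in $E_\mu$ of weight $\eta$ with $(\eta-\mu)(x)=-1$ vanishes on $Z$, so it kills $v$. Hence the vectors of these weights in $E_{u\mu}$ kill $v'=j_u(v)$. On all remaining weight vectors of $E_{u\mu}$, the involution $\theta$ acts by $(\mu-u\mu)(x)$. Now $u\mu-\mu$ is a sum of noncompact simple roots. The number of summands is
\[\tfrac12\sum_{\alpha>0}\bigl((u\mu)_\alpha-\mu_\alpha\bigr)=\tfrac12\sum_{\alpha>0}\bigl((u\mu)_\alpha+|(u\mu)_\alpha|\bigr)=d(u\mu).\]
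So for an orthonormal weight basis $e_i$ of $E_{u\mu}$ we get
\[\sum\langle e_iv',e_iv'\rangle=(-1)^{d(u\mu)}\Bigl\langle\sum e_i^\dagger e_iv',v'\Bigr\rangle=(-1)^{d(u\mu)}c_{u\mu}\,b_\mu(\lambda)\,\langle v',v'\rangle.\]
Since $b_\mu(\lambda)>0$, it follows from \eqref{sign} that $z_{u(\lambda+\mu)}=z_{u\lambda}$.

Comparing two antidominant weights with their sum, we see that $z_{u\lambda}$ depends only on $u$. Taking $\lambda=\omega_\alpha-\rho$ for a noncompact simple root $\alpha$ shows that $u$ and $us_\alpha$ give the same value. So $z$ is constant, and a multiple of our form is positive definite. Finally $D^{**}=D$, because $\D$ is simple and so acts faithfully on $\WW$. This completes the proof of Proposition \ref{compactcase}.

\section{Intertwining Operators}\label{intertwining}
We now allow $T$ to be arbitrary.

\subsection{The Induced Families}\label{families}
Write $T(\R)=T_c\times A$, where $A=\exp\LA$ is the identity component of the real points of the maximal split subtorus. We choose $K$ so that its Cartan involution preserves $T$. Let $L$ be the centralizer of $A$. Its roots are the imaginary roots, and $T'=T\cap L'$ has compact group of real points. The given positive system determines a Borel subgroup $B_L$ of $L$. From now on $P=LU$ and $P'$ denote parabolic subgroups defined over $\R$ with Levi factor $L$. We identify the ring attached to the Borel subgroup $B_LU$ with $\D$ as in Section \ref{GG}. We fix one such parabolic $P_0$ and take $B$ to be the corresponding Borel subgroup.

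We write the group of characters of $T(\R)$ additively, and regard elements of $X$ as characters by restriction. A character is a pair $\chi=(\chi_c,\nu)$, where $\chi_c$ is a character of $T_c$ and $\nu\in\LA^*_\C$. We abbreviate $(d\chi)_\alpha$ to $\chi_\alpha$ and $b_\mu(d\chi)$ to $b_\mu(\chi)$, and we set $\chi^\vee=(\chi_c,-\bar\nu)$. We say that $\chi$ is \emph{dominant} for $P$ if it lies in the closed chamber
\[C_P=\{\chi:\re(\chi_\alpha+\chi_{\bar\alpha})\ge0\text{ for all }\alpha\in\Phi(P)\}.\]
This is a condition on $\re\nu$, and every character lies in some $C_P$.

Let $\WW'$ be the module which Proposition \ref{compactcase} attaches to $L'$. Fix a character $\rho_0$ of $T(\R)$ with differential $\rho-\rho_{P_0}$. For example, one may take $t\mapsto\rho(t)/|\rho(t)|$, or the trivial character if $L=T$. With $\lambda=d\chi|_{\LT'}$, set
\[\sigma(\chi)=\Ind_{L'(\R)Z_L(\R)}^{L(\R)}\bigl(\WW'_\lambda\boxtimes(\chi+\rho_0)\bigr),\qquad I_P(\chi)=\Ind_{P(\R)}^{G(\R)}\sigma(\chi),\]
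where the second induction is normalized. If $\sigma(\chi)$ is nonzero, it is an irreducible discrete series or limit of discrete series of $L(\R)$, twisted by $\nu$ \cite{KZ}. We discard the $\chi_c$ for which it vanishes. We realize $I_P(\chi)$ on a space of $K$-finite functions on $K$ which is independent of $\nu$.

By \eqref{levi}, $\D_L$ acts on $\bigoplus_\chi\sigma(\chi)$, compatibly with $L(\R)$. This action extends to smooth vectors by the Casselman--Wallach theorem. Hence $\D$ acts on $\bigoplus_\chi I_P(\chi)$ by \eqref{action}. An element of $\D_\mu$ maps $I_P(\chi)$ to $I_P(\chi+\mu)$, and it depends polynomially on $\nu$, as one sees by using $\LG=\mathfrak k+\mathfrak p$ to take $u_j\in U(\mathfrak k)$ in \eqref{action}. The normalization cancels the shift by $\rho_P$, so $\LT$ acts on $I_P(\chi)$ by $d\chi$.

\begin{Lemma}\label{functions}
Let $\eta$ be an algebraic character of $L$ with $\eta_\alpha\le0$ for $\alpha\in\Phi(P)$. Then $E_\eta\otimes I_P(\chi)\to I_P(\chi+\eta)$ is surjective. The corresponding map $I_P(\chi)\to\Hom(E_\eta,I_P(\chi+\eta))$ is injective and independent of $\nu$.
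\end{Lemma}

\begin{proof}
Here $E_\eta$ acts by multiplication by functions. The two maps are induced by the surjection of $P$-modules $V_\eta\to\C_\eta$ and by its transpose.
\end{proof}

\begin{Lemma}\label{star}
There is a real form $*$ of $\D$ for which the invariant Hermitian pairings $I_{P_0}(\chi)\times I_{P_0}(\chi^\vee)\to\C$ satisfy $\langle Df,f'\rangle=\langle f,D^*f'\rangle$.
\end{Lemma}

\begin{proof}
The inner product of $\WW'$ pairs $\sigma(\chi)$ with $\sigma(\chi^\vee)$. For these pairings every element of $\D_L$ has an adjoint in $\D_L$: it is given by Proposition \ref{compactcase} on $\D_{L'}$, by $e^\mu\mapsto e^{\bar\mu}$, and by $z\mapsto-\bar z$ on $\LZ$. Twisting by the modular character only shifts $\LZ$ by $\rho_{P_0}$.

The $G(\R)$-translates of the big cell cover $G/P_0$, because $G(\R)$ is Zariski dense. On such a chart $\mathcal U$, integration by parts shows that $D\in\D$ has a formal adjoint in $\D(\mathcal U)\otimes\D_L$. Formal adjoints are unique, also on intersections of charts, since $\D_L$ acts faithfully on $\bigoplus\sigma(\chi)$ and real points are Zariski dense. So they glue to an element $D^*\in\D$, and a partition of unity gives the stated identity. By uniqueness, $*$ is an antilinear anti-involution with $x^*=-\bar x$ on $\LG\oplus\LT$.
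\end{proof}

\subsection{Normalization by $\gamma$-Factors}\label{normalization}
Let $\phi_\chi$ be the Langlands parameter of $\chi$. By the construction of the Langlands correspondence \cite{La}, \cite{Sh}, the parameter of $\sigma(\chi)$ is $\xi\circ\phi_\chi$ for an $L$-embedding $\xi:{}^LT\to{}^LL$ which does not depend on $\chi$. (These references treat antidominant $\lambda$, but neither side changes when $\chi$ is conjugated by $W_n$.) Each orbit $\{\alpha,\bar\alpha\}$ of non-imaginary roots spans a representation of the Weil group, with $L$-factor
\[L_\alpha(s,\chi)=\begin{cases}\Gamma_\R(s+\chi_\alpha+\epsilon_\alpha(\chi))&\text{if }\bar\alpha=\alpha,\\ \Gamma_\C(s+\max(\chi_\alpha,\chi_{\bar\alpha}))&\text{if }\bar\alpha\ne\alpha.\end{cases}\]
Here $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_\C(s)=2(2\pi)^{-s}\Gamma(s)$. The maximum makes sense because $\chi_\alpha-\chi_{\bar\alpha}$ is an integer, depending only on $\chi_c$. The number $\epsilon_\alpha(\chi)\in\{0,1\}$ is determined by $(-1)^{\epsilon_\alpha(\chi)}=\pm\chi(\alpha^\vee(-1))$, with a sign independent of $\chi$. In particular $\epsilon_\alpha(\chi+\mu)\equiv\epsilon_\alpha(\chi)+\mu_\alpha$ modulo $2$. Products of $L$-factors will always be taken over orbits $\{\alpha,\bar\alpha\}$.

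Let $J_{P'|P}(\chi):I_P(\chi)\to I_{P'}(\chi)$ be the standard intertwining operator, and set
\[R_{P'|P}(\chi)=\prod_{\alpha\in\Phi(P)\setminus\Phi(P')}\frac{L_\alpha(1,\chi)}{L_\alpha(0,\chi)}\cdot J_{P'|P}(\chi).\]

\begin{Theorem}[{\cite[Theorem 2.1 and Section 3]{Ar}}]\label{arthur}
For suitable Haar measures, the operators $R_{P'|P}(\chi)$ are rational in $\nu$ on each $K$-type, are unitary for unitary $\chi$, and satisfy $R_{P''|P}=R_{P''|P'}R_{P'|P}$. Suppose that $P$ and $P'$ are adjacent, and put $s(\chi)=\chi_\alpha+\chi_{\bar\alpha}$ for some $\alpha\in\Phi(P)\setminus\Phi(P')$. Then $R_{P'|P}(\chi)$ depends only on $\chi_c$ and $s(\chi)$, and it is holomorphic for $\re s(\chi)\ge0$.
\end{Theorem}

We define
\[\Lambda_P(\chi)=\prod_{\alpha\in\Phi(P)}L_\alpha(1,\chi),\qquad \mathcal F_{P'|P}=\Lambda_{P'}\,R_{P'|P}\,\Lambda_P^{-1}.\]
The function $\Lambda_P$ is holomorphic and nonzero on $C_P$, and $\Lambda_P(\chi+\mu)/\Lambda_P(\chi)$ is rational in $\nu$. The operators $\mathcal F_{P'|P}$ are again multiplicative. They are unitary for unitary $\chi$, since then $L_{-\alpha}(1,\chi)=\overline{L_\alpha(1,\chi)}$. By meromorphic continuation, they preserve the pairing between $I_P(\chi)$ and $I_P(\chi^\vee)$.

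The next result is a functional equation obtained by tensoring with finite dimensional representations, an idea which we take from \cite{VW}.

\begin{Proposition}\label{commute}
For $D\in\D_\mu$ we have $\mathcal F_{P'|P}(\chi+\mu)\,D=c\,D\,\mathcal F_{P'|P}(\chi)$, where $c\ne0$ depends only on $P$, $P'$, $\chi_c$ and $\mu$.
\end{Proposition}

\begin{proof}
Put $\Sigma=\Phi(P)\setminus\Phi(P')$ and $J=J_{P'|P}$. First let $\eta\in X$ satisfy $\eta_\alpha\ge0$ for all $\alpha\in\Phi(P)$. We claim that for $D\in\D_\eta$,
\begin{equation}\label{Jshift}
J(\chi+\eta)\,D\doteq\prod_{\alpha\in\Sigma}(\chi_\alpha)_{\eta_\alpha}\cdot D\,J(\chi),
\end{equation}
where this product is over all roots in $\Sigma$. Since $J$ commutes with $\D_0$, it suffices to compare the two resulting maps $V\otimes I_P(\chi)\to I_{P'}(\chi+\eta)$, where $V=V_\eta$. We may take $\nu$ generic and in the domain of convergence.

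The weight $\eta$ is conjugate under the Weyl group of $L$ to a dominant weight for $B_LU$, so $V^\eta$ is a $P$-submodule of $V$. The quotient of $V\otimes I_P(\chi)$ by $\Ind(V^\eta\otimes\sigma(\chi))$ has infinitesimal characters $d\chi+\eta'$ with $\eta'|_\LA\ne\eta|_\LA$. For generic $\nu$ none of these is conjugate to $d\chi+\eta$, because a conjugating element would fix $\LA$ pointwise. It is therefore enough to compare the two maps on $\Psi\in\Ind(V^\eta\otimes\sigma(\chi))$.

As an element of the representation induced from $P'$, the vector $(1\otimes J)\Psi$ is $g\mapsto\int n\Psi(gn)\,dn$, where $n$ runs over a subgroup of the unipotent radical of $P'$. It thus satisfies the hypothesis of Proposition \ref{leading} for $P'$, and its $V^\eta$-component is $\int\Psi(gn)\,dn$. Applying that proposition to $P'$ and to $P$, we get
\[m_G\bigl((1\otimes J)\Psi\bigr)\doteq p^{P'}_\eta(\chi)\,J(m_L\circ\Psi),\qquad J\bigl(m_G(\Psi)\bigr)\doteq p^P_\eta(\chi)\,J(m_L\circ\Psi).\]
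The ratio $p^P_\eta/p^{P'}_\eta$ is the product in \eqref{Jshift}, which proves the claim.

We have $\mathcal F_{P'|P}=J\prod_{\alpha\in\Sigma}\gamma_\alpha$, over orbits, where $\gamma_\alpha(\chi)=L_{-\alpha}(1,\chi)/L_\alpha(0,\chi)$. If $\alpha$ is real, then a shift of $\chi$ by a weight $\mu$ with $\mu_\alpha=1$ multiplies $\gamma_\alpha$ by $\pm2\pi/\chi_\alpha$. If $\alpha$ is not real, the reflection formula gives
\[\gamma_\alpha(\chi)=\pm(2\pi)^{\chi_\alpha+\chi_{\bar\alpha}-1}\,\Gamma(1-\chi_{\bar\alpha})/\Gamma(\chi_\alpha).\]
In either case $\gamma_\alpha(\chi)/\gamma_\alpha(\chi+\eta)\doteq\prod_{\beta\in\{\alpha,\bar\alpha\}}(\chi_\beta)_{\eta_\beta}$. With \eqref{Jshift}, this proves the proposition for $\mu=\eta$.

For arbitrary $\mu$, take $\eta=2k\rho_P$ with $k$ so large that the proposition holds for both $\eta$ and $\mu+\eta$. The desired identity at $\chi$ then holds on $E_\eta I_P(\chi-\eta)$. By Corollary \ref{bfunction}, this is all of $I_P(\chi)$ for generic $\nu$, since no imaginary root contributes to $b_{-\eta}$.
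\end{proof}

\subsection{Absence of Poles}
The integral defining $J_{P|P'}$ converges for $\chi$ in the interior of $C_{P'}$. We now show that $\mathcal F_{P|P'}$ is holomorphic on the other side.

\begin{Proposition}\label{holomorphy}
The operator $\mathcal F_{P|P'}(\chi):I_{P'}(\chi)\to I_P(\chi)$ is holomorphic at every point of $C_P$.
\end{Proposition}

\begin{proof}
Factoring along a minimal gallery, we reduce to the following statement. Let $P$ and $P'$ be adjacent, let $\Sigma=\Phi(P)\setminus\Phi(P')$, and let $s$ be as in Theorem \ref{arthur}. Then $\mathcal F=\mathcal F_{P|P'}$ is holomorphic wherever $\re s(\chi)\ge0$.

Let $\Pi$ be the set of characters at which some matrix entry of $\mathcal F$ is not holomorphic. It has three properties.
\begin{enumerate}
\item[(a)] If $\chi\in\Pi$ and $b_\mu(\chi)\ne0$, then $\chi+\mu\in\Pi$. Indeed, $b_\mu(\chi)\mathcal F(\chi)\doteq\sum e^i\mathcal F(\chi+\mu)e_i$ by Corollary \ref{bfunction} and Proposition \ref{commute}.
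\item[(b)] If $\chi\in\Pi$, then $\chi-2\rho_P\in\Pi$. Otherwise $e\,\mathcal F$ would be holomorphic at $\chi$ for all $e\in E_{-2\rho_P}$, and then so would $\mathcal F$, by the injectivity in Lemma \ref{functions}.
\item[(c)] If $\re s(\chi)\le0$ and $L_\alpha(1,\chi)$ is finite for all $\alpha\in\Sigma$, then $\chi\notin\Pi$. Indeed, $\mathcal F=R_{P|P'}\prod_{\alpha\in\Sigma}L_\alpha(1,\chi)/L_{-\alpha}(1,\chi)$, and $R_{P|P'}$ is holomorphic for $\re s\le0$.
\end{enumerate}

Suppose that $\chi\in\Pi$ and $\re s(\chi)\ge0$. Take a generic rational point near $\re(d\chi)+\varepsilon\rho_P$, for small $\varepsilon>0$, where the real part is taken with respect to $X\otimes\R$. Rescaling it, we obtain $\mu_1\in X$ such that
\begin{itemize}
\item $(\mu_1)_\alpha<0$ for every root $\alpha$ with $\re\chi_\alpha<0$,
\item $(\mu_1)_\alpha\ne(\mu_1)_{\bar\alpha}$ for every non-real $\alpha\in\Sigma$, and
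\item $s(\mu_1)=k\,s(2\rho_P)$ for some integer $k>0$.
\end{itemize}
The set $\Sigma$ contains at most one real root $\beta$, and $\beta^\vee$ is then proportional to $s$. If $\beta$ exists and $\chi_\beta\in\Z$, choose $\mu_2\in X$ with $(\chi+\mu_2)_\beta=0$; this is possible because $G$ is simply connected. Otherwise choose any $\mu_2\in X$ with $\re s(\chi+\mu_2)\le0$.

For large $n$ we have $b_{\mu_2+n\mu_1}(\chi)\ne0$. So (a), followed by $kn$ applications of (b), gives
\[\chi_n:=\chi+\mu_2+n(\mu_1-2k\rho_P)\in\Pi.\]
But $s(\chi_n)=s(\chi+\mu_2)$ has nonpositive real part. If $\beta$ exists, then $(\chi_n)_\beta$ is not a negative integer, so $L_\beta(1,\chi_n)$ is finite. For non-real $\alpha\in\Sigma$, the sum of $(\chi_n)_\alpha$ and $(\chi_n)_{\bar\alpha}$ is independent of $n$, while their difference tends to infinity. So $L_\alpha(1,\chi_n)$ is also finite for large $n$. This contradicts (c).
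\end{proof}

\section{Proofs of Main Theorems}\label{proofs}
We construct $\WW$ and prove Theorem \ref{main} in Sections \ref{construction}--\ref{simplicity}, and we prove Theorem \ref{converse} in Section \ref{tempered}.

\subsection{Construction and Coinvariants}\label{construction}
Fix $\chi_c$ and a $K$-type $\tau$. Let $\WW[\chi_c,\tau]$ be the space of families $f=(f_P)$ of meromorphic functions of $\nu$, with values in the $\tau$-isotypic part of $I_P(\chi)$, such that
\begin{enumerate}
\item[(i)] $f_{P'}=\mathcal F_{P'|P}f_P$ for all $P$ and $P'$,
\item[(ii)] $f_P/\Lambda_P$ is a rational function of $\nu$, and
\item[(iii)] $f_P$ is holomorphic at every point of $C_P$.
\end{enumerate}
Set $\WW=\bigoplus_{\chi_c,\tau}\WW[\chi_c,\tau]$, with $T_c$ acting through $\chi_c$.

For $D\in\D_\mu$, define $Df$ by $(Df)_{P_0}(\chi+\mu)=Df_{P_0}(\chi)$ and by condition (i). Proposition \ref{commute} gives $(Df)_P(\chi+\mu)\doteq Df_P(\chi)$ for every $P$, so $Df$ satisfies (ii). To check (iii), suppose that $\chi+\mu\in C_P$, and choose $P'$ with $\chi\in C_{P'}$. Then $(Df)_{P'}$ is holomorphic at $\chi+\mu$. By Proposition \ref{holomorphy}, so is $(Df)_P=\mathcal F_{P|P'}(Df)_{P'}$. Thus $\WW$ is a $(\D,K\times T_c)$-module.

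\begin{proof}[Proof of Theorem \ref{main}(2)]
On a fixed $K$-type, the operators $R_{P'|P}$ for adjacent pairs have poles along finitely many hyperplanes $s=c$, all with $\re c\ne0$. Let $\mathcal U_P\subseteq\LA_\C^*$ be the complement of those hyperplanes which do not meet $C_P$. These Zariski open sets cover $\LA^*_\C$. If a wall separates $C_P$ from $C_{P'}$, then all the hyperplanes parallel to it have been removed from $\mathcal U_P\cap\mathcal U_{P'}$. Factoring along a minimal gallery, we see that $R_{P'|P}$ is regular and invertible on this intersection.

The $R_{P'|P}$ are therefore the transition functions of an algebraic vector bundle $\mathcal E$ on $\LA^*_\C$. Conditions (i)--(iii) say exactly that $(f_P/\Lambda_P)$ is a rational section of $\mathcal E$ which is regular at every point. So $\WW[\chi_c,\tau]$ is a finitely generated projective $\Sym(\LA_\C)$-module. For $\chi\in C_P$, the evaluation $f\mapsto f_P(\chi)$ identifies its fiber at $\nu$ with the $\tau$-isotypic part of $I_P(\chi)$. Summing over $\tau$, we get an isomorphism of $(\LG,K)$-modules $\Theta(\chi)\cong I_P(\chi)$.
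\end{proof}

\subsection{The Inner Product}\label{unitarity}
\begin{proof}[Proof of Theorem \ref{main}(3)]
Suppose that $\chi\in C_P$ and that $\re\nu$ stays bounded. The denominators of $f_P/\Lambda_P$ are then bounded away from zero. Since the roots in $\Phi(P)$ span $\LA^*$, Stirling's formula shows that $f_P(\chi)$ decays exponentially in $\operatorname{Im}\nu$. We may therefore define a positive definite form by integrating over the unitary characters:
\[\langle f,f'\rangle=\int\langle f_{P_0}(\chi),f'_{P_0}(\chi)\rangle\,d\chi.\]

Let $*$ be the real form of Lemma \ref{star}, and let $D\in\D_\mu$. Let $f$ and $f'$ have $T_c$-weights $\chi_c$ and $\chi_c+\mu$. Consider the meromorphic function
\[\varphi(\nu)=\bigl\langle Df_{P_0}(\chi),\,f'_{P_0}((\chi+\mu)^\vee)\bigr\rangle=\bigl\langle f_{P_0}(\chi),\,D^*f'_{P_0}((\chi+\mu)^\vee)\bigr\rangle.\]
Its integral over $\re\nu=-\mu|_\LA$ is $\langle Df,f'\rangle$, and its integral over $\re\nu=0$ is $\langle f,D^*f'\rangle$. Choose $P$ with $-\mu\in C_P$. Since $\mathcal F_{P|P_0}$ preserves the pairings, Proposition \ref{commute} gives
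\[\varphi(\nu)\doteq\bigl\langle Df_P(\chi),\,f'_P((\chi+\mu)^\vee)\bigr\rangle.\]
If $\re\nu=-t\mu|_\LA$ with $0\le t\le1$, then both $\chi$ and $(\chi+\mu)^\vee$ lie in $C_P$. So $\varphi$ is holomorphic and exponentially decreasing on this strip. Shifting the contour gives $\langle Df,f'\rangle=\langle f,D^*f'\rangle$.

For some nonzero polynomial $q$, the space $\WW[\chi_c,\tau]$ contains every $f$ for which $f_{P_0}/(q\Lambda_{P_0})$ is a polynomial. Polynomials are dense in $L^2$ of an exponentially decreasing measure. Hence the completion of $\WW$ is the full direct integral of the $I_{P_0}(\chi)\boxtimes\chi$.
\end{proof}

\subsection{Simplicity and Growth}\label{simplicity}
\begin{proof}[Proof of Theorem \ref{main}(1)]
Let $M$ be a nonzero submodule of $\WW$, and assume first that it is stable under $T_c$. It contains a nonzero $f\in\WW[\chi_c,\tau]$ for some $\chi_c$ and $\tau$. Let $\chi=(\chi_c,\nu)$ with $\nu$ arbitrary, and choose $P$ with $\chi\in C_P$. The algebraic characters $\eta$ of $L$ which are trivial on $T_c$ and strictly dominant for $P$ are Zariski dense in $\LA_\C^*$. We may therefore choose one such that $f_P(\chi+\eta)$ is not killed by the intertwining operator to the opposite parabolic. By Langlands' theorem \cite{La}, such a vector generates $I_P(\chi+\eta)$. So $M$ surjects onto $I_P(\chi+\eta)$, and by Lemma \ref{functions} it surjects onto $I_P(\chi)$. Since $\nu$ was arbitrary, Nakayama's lemma shows that $M$ contains the whole $\chi_c$-component of $\WW$.

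Any other component has the form $\chi_c+\mu$ with $\mu\in X$. Since $\WW'$ is simple, the space $E_\mu$ for $L$ acts by a nonzero map from $\sigma(\chi)$ to $\sigma(\chi+\mu)$. By Proposition \ref{leading}, $E_\mu I_P(\chi)\ne0$ for generic $\nu$. So $M$ meets every component, and $M=\WW$.

We now remove the assumption on $T_c$. Every $\D$-submodule is stable under the identity component of $T_c$, and we have just seen that $\WW$ is cyclic. The finitely many $T_c$-translates of a maximal submodule intersect in zero, so $\WW$ is semisimple. A $\D$-endomorphism of $\WW$ induces maps between the fibers $I_P(\chi)$ having the same $d\chi$. Distinct characters with the same differential differ on $Z_L(\R)$, because $T(\R)=Z_L(\R)T'(\R)$ and $T'(\R)$ is connected. For strictly dominant $\nu$, the Langlands classification then shows that there are no nonzero maps between the corresponding $I_P(\chi)$. So every $\D$-endomorphism commutes with $T_c$, and hence is zero or invertible. Therefore $\WW$ is simple.

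The ring $\D$ is a filtered quantization of $\Xbar$ \cite[Section 3.6]{GR}, which is a conical symplectic singularity \cite{Ga}. For such an algebra, a simple module $M$ satisfies the Bernstein inequality $2\GKdim M\ge\GKdim(\D/\operatorname{Ann}M)$ \cite{Lo}. Since $\D$ is simple, $\GKdim\WW\ge\dim Y$.

For the opposite inequality, choose a smooth connected affine subvariety $\mathcal U\subseteq K_\C$ which is \'etale over $G/P_0$. The \'etale map $\mathcal U\times Y_L\to Y$ gives a homomorphism $\D\to\D(\mathcal U)\otimes\D_L$. Functions which are $K$-finite extend to regular functions on $K_\C$, where \eqref{action} continues to hold. So restriction is a $\D$-linear map $\WW\to\mathcal O(\mathcal U)\otimes\NN$. Here $\NN$ is the $\D_L$-module spanned by the elements $v\otimes\Lambda_{P_0}r$, where $v\in\sigma(\chi_c,0)$ and $r$ is a rational function of $\nu$ with poles on hyperplanes $s=c$. For suitable $\mathcal U$ this map is nonzero, hence injective. It thus suffices to show that $\GKdim\NN\le\dim Y_L$.

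Apply all words of length at most $n$ in a finite subset of $\D_L$ to one element $v\otimes\Lambda_{P_0}r$. We count the results using \eqref{levi}.
\begin{itemize}
\item The vectors which arise in $\WW'$ span a space of dimension $O(n^{\dim Y_{L'}})$, because $\WW'$ embeds in the sections of a holonomic module over an affine open subset of $Y_{L'}$.
\item There are $O(n^{\dim Z_L-\dim A})$ characters of the compact part of $Z_L(\R)$ which arise.
\item Each function of $\nu$ which arises is one of finitely many fixed products of Gamma functions, times a rational function. These rational functions have a common denominator of degree $O(n)$ and numerators of degree $O(n)$. So they span a space of dimension $O(n^{\dim A})$.
\end{itemize}
The exponents add up to $\dim Y_L$, as required.
\end{proof}

\subsection{Temperedness and Uniqueness}\label{tempered}
\begin{Definition}\label{unitaryrep}
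A \emph{unitary representation of $(\D,*)$} is a separable unitary representation $\HH$ of $G(\R)\times T(\R)$, together with an action of $\D$ on a dense, $K\times T(\R)$-stable subspace $\Sm$ of smooth $K\times T_c$-finite vectors. We require that this action extend the derived action of $\LG\oplus\LT$, that $\D\otimes\Sm\to\Sm$ be $K\times T(\R)$-equivariant, and that $\langle Dv,v'\rangle=\langle v,D^*v'\rangle$.
\end{Definition}

The completion of $\WW$ is an example, with $\Sm$ the span of the $A$-translates of $\WW$. Indeed, $A$ acts by exponential functions of $\nu$, and these are bounded on the strips used in Section \ref{unitarity}.

We will use the following case of a theorem of Salamanca-Riba \cite{SR}. Suppose that an irreducible unitary representation has integral infinitesimal character $\lambda$ with $|\lambda_\alpha|\ge2$ for all roots $\alpha$. Then it is cohomologically induced from a $\theta$-stable Borel subalgebra. In particular it is tempered, and it is a discrete series if there is a compact Cartan subgroup.

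\begin{proof}[Proof of Theorem \ref{converse}]
We begin with (2). Let $M$ be such a module. Its nonzero weight spaces are irreducible unitary $(\LG,K)$-modules. After twisting by some $F_w$, we have $M_\lambda\ne0$ for an antidominant $\lambda$. Then $M_{\lambda-2\rho}\ne0$ by Corollary \ref{bfunction}, and this module is a discrete series by \cite{SR}. It is therefore an antidominant weight space of the module $\WW$ attached to some Borel subgroup containing $T$. Identify the two rings of differential operators by a right translation, so that the antidominant chambers correspond. The two simple modules now share a weight space, so they are isomorphic.

For (1), we first show that the spectral measure of $T(\R)$ gives no mass to any hyperplane $\nu(y)=0$, where $0\ne y\in\LA$. Let $v\in\Sm$ be a $T_c$-eigenvector, with spectral measure $m$, and let $\mu\in X$ satisfy $\mu(y)\ne0$. For $a\in A$ put $a_t=a\exp(ty)$. By Corollary \ref{bfunction},
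\[\int\chi(a_t)\,b_\mu(\chi)\,dm(\chi)=\langle a_tb_\mu v,v\rangle=\mu(a_t)^{-1}\sum\langle a_te_iv,(e^i)^*v\rangle.\]
This tends to zero as $t\mu(y)\to+\infty$. Averaging over $t$ shows that the integral of $\chi(a)b_\mu(\chi)$ over the hyperplane vanishes for all $a$. Hence $b_\mu$ vanishes almost everywhere on the hyperplane, for every such $\mu$. But for each $\chi$ there is such a $\mu$ with $b_\mu(\chi)\neq0$: choose it in a Weyl chamber whose closure contains $\re(d\chi)$. So the hyperplane has measure zero. Thus, for almost all $\chi$, the number $\chi_\alpha$ is real only when $\alpha$ is an imaginary root.

Decompose $\HH=\int^\oplus\HH_\chi$ under $T(\R)$, and fix a dense $(\D,K\times T_c)$-submodule of $\Sm$ of countable dimension. For almost all $\nu$, its images $\Sm_\chi\subseteq\HH_\chi$ are dense subspaces of smooth vectors. If $D\in\D$ commutes with $A$, then $\langle aDv,v'\rangle=\langle av,D^*v'\rangle$ for all $a\in A$. So $D$ and $D^*$ are adjoint in almost every fiber, and in particular they preserve the kernel of the projection to that fiber. Hence $\D^A$ acts on $\bigoplus_{\chi_c}\Sm_{(\chi_c,\nu)}$ for almost all $\nu$. It suffices to show that, for these $\nu$, each $\Sm_\chi$ is a direct sum of tempered $(\LG,K)$-modules.

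Choose $\mu$ in the root lattice of $L$, in the same closed chamber for $L$ as $d\chi$, with $|\mu_\alpha|\ge2$ for all imaginary roots $\alpha$. Then $b_\mu(\chi)\ne0$, and $\chi'=\chi+\mu$ is unitary with regular differential. The proof of Corollary \ref{bfunction} gives
\[\Sm_\chi\cong\D_{-\mu}\otimes_{\D_0}\Sm_{\chi'}.\]
The module $\Sm_{\chi'}$ is unitary with infinitesimal character $d\chi'$, so it is a direct sum of irreducible modules. Let $\pi$ be one of them. By \cite[Theorem 16.10]{Kn}, $\pi$ is unitarily induced from a representation of a Levi subgroup whose infinitesimal character is real on the derived group. The values of that infinitesimal character on coroots are real numbers of the form $\chi'_\alpha$. They are therefore integers of absolute value at least $2$. By \cite{SR}, $\pi$ is tempered.

A tempered representation with regular infinitesimal character is irreducibly induced from a discrete series \cite{KZ}. So $\pi\cong I_{P_1}(\chi_1)$ for a unitary character $\chi_1$ of some real maximal torus $T_1$. Identify $T_1$ with $T$ by a complex inner automorphism taking $d\chi_1$ to $d\chi'$. The two real structures on $T$ then differ by an element of $W$. Both send the regular element $d\chi'$ to its negative, so they coincide. In particular $\mu$ is unitary on $T_1(\R)$. By Section \ref{GG}, the family $I_{P_1}$ is a $\D$-module, and Corollary \ref{bfunction} gives
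\[\D_{-\mu}\otimes_{\D_0}\pi\cong I_{P_1}(\chi_1-\mu).\]
This is a finite direct sum of irreducible tempered modules, since $\chi_1-\mu$ is unitary.
\end{proof}

\subsection{Consequences for the Langlands Classification}
Up to conjugacy, $G$ has finitely many real maximal tori, so Theorem \ref{main} produces finitely many modules $\WW$. Together they account for the admissible dual and the tempered dual.

\begin{Corollary}\label{howe}
The modules $\WW$ have the following properties.
\begin{enumerate}
\item The module $\Theta(\chi)$ is nonzero if and only if $\chi_\alpha<0$ for every positive imaginary root $\alpha$ outside the span of the noncompact simple imaginary roots. If $G$ is quasi-split, the positive system can be chosen so that $\Theta(\chi)\ne0$ for all $\chi$.
\item The module $\Theta(\chi)$ has finite length, and its irreducible quotients have Langlands parameter $\xi\circ\phi_\chi$. If $\Theta(\chi)\ne0$ and $\chi$ lies in the interior of some $C_P$, there is exactly one such quotient.
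\item Every irreducible $(\LG,K)$-module is a quotient of some $\Theta(\chi)$.
\item An irreducible unitary representation of $G(\R)$ is tempered if and only if it is weakly contained in a unitary representation of $(\D,*)$, for some $T$ and some real form $*$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The condition in (1) describes the weights of $\WW'$ given in Proposition \ref{compactcase}. If $G$ is quasi-split then so is $L'$, and $L'$ then has a positive system in which all simple roots are noncompact. Part (2) follows from Theorem \ref{main}(2) and the definition of the Langlands correspondence \cite{La}.

Every discrete series of $L(\R)$, twisted by a character of $A$, has the form $\sigma(\chi)$ for some positive system. Every irreducible tempered representation is a summand of one which is unitarily induced from a discrete series \cite{KZ}. Together with the Langlands classification, these two facts give (3). They also show that every irreducible tempered representation is weakly contained in the completion of some $\WW$, since Haar measure has full support. The other direction of (4) is Theorem \ref{converse}(1).
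\end{proof}

\end{document}
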